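# Simulating Random Quantum Circuits of Depth Three: Measurement-Induced Entanglement and Arbitrary Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study classical simulation of noiseless quantum circuits made of three layers of Haar-random two-qubit gates. Depth three is the first depth at which exact simulation is hard in the worst case (Terhal and DiVincenzo '04). Napp, La Placa, Dalzell, Brandão and Harrow ('22) conjectured that some periodic, worst-case hard architecture can nevertheless be simulated approximately on average, and suggested that every depth-three architecture on qubits can.

We prove that every such architecture, with arbitrary connectivity, can be sampled to inverse-polynomial total variation error in polynomial time. Any given output probability can also be estimated to within $2^{-n}/\mathrm{poly}(n)$. Earlier proofs required a specially designed non-periodic architecture or an unproved hypothesis of short-range conditional correlations. The main ingredient is an inequality showing that measurement-induced entanglement contracts by a factor $11/12$ for every two gates traversed, on any graph. On two-dimensional grids, we also prove that space-evolving block decimation is efficient when its state is compressed at logarithmic intervals.

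## 1 Introduction

A *depth-three architecture* on $n$ qubits consists of three layers, each a collection of disjoint pairs of qubits. Placing an independent Haar-random element of $U(4)$ on each pair gives a random circuit $C$, with output distribution
$$p_C(x)=|\langle x|C|0^n\rangle|^2 .$$
Circuits of depth two can be simulated exactly. At depth three, exact simulation in the worst case would collapse the polynomial hierarchy, even on the planar brickwork architecture [TD04, NLD+22]. Depth three is therefore the first place where one can ask whether *random* circuits give a quantum advantage.

**Previous work.** Napp et al. [NLD+22] introduced two simulation algorithms for shallow circuits on a grid: space-evolving block decimation (SEBD) and Patching. They proved efficient average-case simulation for an "extended brickwork" architecture whose unit cell grows with $n$. For ordinary brickwork they gave numerical and heuristic evidence.

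Their Conjecture 1 asks for a periodic architecture that is hard in the worst case and that their algorithms simulate approximately in polynomial time. They also wrote that "it seems plausible that *any* depth-3 random circuit family on qubits is efficiently simulable."

The obstruction to such algorithms is *measurement-induced entanglement*: measuring some qubits can entangle others that are far apart. Bene Watts, Gosset, Liu and Soleimanifar [BGLS25] gave an efficient algorithm in two dimensions under the hypothesis that this entanglement has short range. McGinley, Ho and Malz [MHM24] proved that it has long range in several architectures of large constant depth. The shallow side of the predicted transition has remained conjectural; see [LMSG26] for a recent account.

**Our results.** We prove the suggestion of [NLD+22], with no assumption on the geometry. We assume that each qubit is acted on by some gate.

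**Theorem 1 (Short version of Theorem 14).** *There is a randomized classical algorithm, running in time $\mathrm{poly}(n,1/\varepsilon,1/\delta)$, with the following guarantees on every depth-three architecture.*

1. *With probability at least $1-\delta$ over $C$, it samples from a distribution within total variation distance $\varepsilon$ of $p_C$.*
2. *For any fixed $x$, with probability at least $1-\delta$ over $C$ and its own randomness, it estimates $p_C(x)$ to within $\varepsilon 2^{-n}$.*

For comparison, exact tensor contraction [MS08] takes time $2^{O(\sqrt n)}$ on a square grid and exponential time on an expander.

We also prove that measurement-induced entanglement has short range. Distances refer to the graph in which two qubits are adjacent if they share a gate.

**Theorem 2.** *Fix a depth-three architecture, a qubit $v$, and a set of qubits $F\not\ni v$. Measure all qubits outside $F\cup\{v\}$ in the computational basis, and let $\sigma_v$ be the resulting state of $v$. Then, averaging over the circuit and the Born outcomes,*
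$$\mathbb E\,[1-\lambda_{\max}(\sigma_v)]\le 5\,(11/12)^{\operatorname{dist}(v,F)/2}.$$

On brickwork, Theorem 1 gives the separation between worst-case and average-case simulation asserted in Conjecture 1 of [NLD+22]. That conjecture also names particular algorithms. Theorem 16 proves the conjectured guarantees for SEBD when it compresses its state once every $O(\log(n/\varepsilon\delta))$ columns. We do not analyze compression after every column, or Patching. We also do not obtain the nearly linear running time of their stronger Conjecture 1′; our exponents are large and unoptimized.

### 1.1 Further related work

The transition in measurement-induced entanglement at finite depth was studied by Bao, Block and Altman [BBA24]. On trees, related transitions have been located by linearizing a recursion for the smaller Schmidt coefficient [NRSR21, FSN23]. There are also polynomial-time samplers for noisy circuits, such as [AGL+23, NRY+26], whose analyses depend on the noise.

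Several of our ingredients have precedents.

- Recursing on modified instances to handle cycles is the correlation decay method of Weitz [Wei06] and Gamarnik and Katz [GK12].
- Comparing two states through their conditional states on a subsystem is the basis of the certification protocols in [HPS24, GHO25].
- The reduction from sampling to conditional states is the gate-by-gate algorithm of Bravyi, Gosset and Liu [BGL22], which was applied to shallow circuits in [BGLS25].
- Lemma 12 uses Zinkevich's analysis of online gradient ascent [Zin03].

## 2 Overview

### 2.1 Tensor network perspective

Fix the measurement outcomes. A first-layer gate applied to $|00\rangle$ is a random two-qubit vector. So is a third-layer gate whose outputs have been measured. We call these tensors *links*. Only the middle layer contributes tensors with four legs, and every connection between two of them passes through a link.

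Leaving one leg open gives a vector in $\mathbb C^2$. Our goal is to show that its direction depends little on distant tensors, and to compute that direction.

### 2.2 Previous approaches

Averages of polynomials in the gates can be written as partition functions of spin models. However, the entanglement of a normalized post-measurement state is not a polynomial. The spin model calculations of [NLD+22] therefore concern a proxy, in which outcomes have weights different from their Born weights. Recursions on trees can use the correct weights, but they rely on the independence of different branches.

### 2.3 New approach

**Distance to a line.** We compare an amplitude vector $\varphi$ with a reference vector $\psi$ through $\min_z\|\varphi-z\psi\|^2$. The minimization removes the scalar factor, which depends on the whole network. The result is still quadratic in $\varphi$, so it carries exactly the Born weight.

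**Contraction.** Passing through a link halves this quantity on average. Behind a gate there are three legs, which may be entangled with one another. We bound their joint contribution by three single-leg contributions, each obtained by closing the other two legs with fresh random vectors. The coefficients are $1/2$, $2/3$ and $2/3$. A gate followed by a link thus contributes
$$\frac12\left(\frac12+\frac23+\frac23\right)=\frac{11}{12}<1.$$
Closing legs produces another network of the same kind, so this bound can be iterated on any graph.

**From decay to an algorithm.** On an expander, we cannot afford to contract a ball of logarithmic radius. We run the recursion itself instead. Its branches are truncated in different places, so their answers need not be consistent with any one state. Each branch therefore returns a $2\times2$ *certificate*, which is a quadratic form that cannot be small in two orthogonal directions. Certificates can be combined through a gate with an arbitrarily small additive loss.

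### 2.4 Organization

Section 3 contains preliminaries. Section 4 proves the contraction and Theorem 2. Section 5 gives the algorithm for arbitrary connectivity, and Section 6 treats SEBD. One explicit Haar integral is deferred to Appendix A.

## 3 Preliminaries

We use the real-number model customary for tensor network algorithms. Arithmetic, square roots, logarithms, and uniform or Gaussian samples have unit cost, and matrix diagonalization has polynomial cost. Haar-random single-qubit gates can be absorbed into adjacent two-qubit gates, so we omit them.

### 3.1 An entanglement potential

For vectors in the same space, define
$$D(\varphi\mid\psi):=\min_{z\in\mathbb C}\|\varphi-z\psi\|^2 .$$
For any linear map $T$, the function $\varphi\mapsto D(T\varphi\mid T\psi)$ is a positive semidefinite quadratic form that vanishes at $\psi$. For $\rho\succeq0$, let $\varphi,\psi$ be independent centered complex Gaussian vectors with covariance $\rho$, and set
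$$\Phi(\rho):=\mathbb E\,D(\varphi\mid\psi),\qquad \gamma(\rho):=\operatorname{Tr}\rho-\lambda_{\max}(\rho).$$
The function $\Phi$ is unitarily invariant and homogeneous of degree one. Since linear images of Gaussian vectors are Gaussian,
$$\Phi(T\rho T^\dagger)=\mathbb E\,D(T\varphi\mid T\psi).\tag{1}$$

**Lemma 3.** *We have $\gamma(\rho)\le\Phi(\rho)\le\operatorname{Tr}\rho$, and $\Phi(\rho)=0$ if $\rho$ has rank at most one. If $\sigma$ is a $2\times2$ matrix with eigenvalues $x,y>0$, and $u$ is a uniform unit vector in $\mathbb C^2$, then*
$$\Phi(\sigma)=\int_0^1\frac{dt}{t/x+(1-t)/y}=\mathbb E\,\frac1{u^\dagger\sigma^{-1}u}.\tag{2}$$

*Proof.* For $\rho\ne0$, averaging over $\varphi$ gives $\Phi(\rho)=\operatorname{Tr}\rho-\mathbb E[\psi^\dagger\rho\psi/\|\psi\|^2]$. This proves the first assertions.

In dimension two, write $|\psi_0|^2=x\xi$ and $|\psi_1|^2=y\xi'$ in an eigenbasis of $\sigma$, where $\xi,\xi'$ are independent standard exponentials. Then
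$$\Phi(\sigma)=\mathbb E\,\frac{xy(\xi+\xi')}{x\xi+y\xi'}.$$
Both $\xi'/(\xi+\xi')$ and $|u_0|^2$ are uniform on $[0,1]$, which gives (2). ∎

### 3.2 Networks

A *network* is a finite tensor network with legs of dimension two and with the following kinds of nodes:

- *caps*, which are fixed nonzero vectors with one leg;
- *links*, which are uniform random unit vectors in $\mathbb C^2\otimes\mathbb C^2$;
- *gates*, which are Haar-random elements of $U(4)$ and have four legs;
- at most one *boundary*, which is a fixed tensor with any number of legs and an additional environment index.

The random nodes are independent, and **no bond joins two gate legs**. Legs that belong to no bond are called *roots*.

Contracting a network $N$ gives a matrix $Z$ whose rows are indexed by the roots and whose columns are indexed by the environment. Without a boundary, $Z$ is a vector. We write $\rho(N)=ZZ^\dagger$. Let $r(N)$ be the least number of random nodes on a path from a root to the boundary, or $\infty$ if there is no such path.

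**Lemma 4.** *Consider a depth-three architecture, possibly with idle qubits. Let $A$ be a set of one or two qubits on which no third-layer gate acts, and let $F$ be disjoint from $A$. Start with any fixed pure state on $F$ and $|0\rangle$ elsewhere. After the circuit, measure all qubits outside $A\cup F$, together with any fixed subset of $F$. Let $\rho_y$ be the unnormalized state of $A$ for the outcome $y$.*

*Conditionally on the gates touching $F$, we have $\rho_y=\rho(N_y)$ for a network with $|A|$ roots and $r(N_y)\ge\operatorname{dist}(A,F)-1$. If $F$ is empty, this network has no boundary.*

*Proof.* Merge the input on $F$, the gates touching $F$, and the outcomes on $F$ into the boundary. The unmeasured qubits of $F$ form the environment. Every other gate in the first or third layer becomes a link, together with its inputs or outcomes. The remaining inputs and outcomes are caps.

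Two second-layer gates never share a qubit, so they are not bonded. A path from a root to the boundary through $r$ random nodes gives a chain of $r+1$ overlapping circuit gates from $A$ to $F$. ∎

## 4 Decay of measurement-induced entanglement

**Setup.** On $\mathbb C^d\otimes\mathbb C^2$, where $d\in\{2,4\}$, define $P_g=g^\dagger\otimes I$ and $Q_h=I\otimes h^\dagger$. For standard complex Gaussian vectors $g\in\mathbb C^d$ and $h\in\mathbb C^2$, put
$$a(\varphi\mid\psi)=\mathbb E\,D(P_g\varphi\mid P_g\psi),\qquad b(\varphi\mid\psi)=\mathbb E\,D(Q_h\varphi\mid Q_h\psi).$$

A random node that carries a root acts as a linear map from its other legs to that root. After multiplication by $\sqrt2$, a link acts as a matrix $L$ that is uniform on the Frobenius sphere of radius $\sqrt2$. With the same scaling, a gate acts as
$$G:\mathbb C^4\otimes\mathbb C^2\to\mathbb C^2,\qquad (G\varphi)_j=\sqrt2\sum_{i=0}^1\sum_{k=0}^3U_{(j,i),k}\,\varphi_{k,i},$$
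where $U$ is Haar in $U(4)$. This applies to each of the four legs, since transposing $U$ or exchanging the qubits preserves Haar measure. For $T\in\{L,G\}$ we have
$$\mathbb E\,T^\dagger T=I,\qquad \|T\|^2\le4 .$$
Finally, put $K(\varphi\mid\psi)=\mathbb E\,D(G\varphi\mid G\psi)$.

### 4.1 Exact formulas

The quantities $D,a,b,K$ are unchanged by rescaling $\psi\ne0$, and by applying the same product unitary to $\varphi$ and $\psi$. We may therefore assume
$$\psi=\sqrt p\,|0,0\rangle+\sqrt q\,|1,1\rangle,\qquad p+q=1,\quad p\ge q .$$
An orthonormal basis of $\psi^\perp$ consists of $\psi'=\sqrt q\,|0,0\rangle-\sqrt p\,|1,1\rangle$ and the vectors $|k,i\rangle$ with $k\ne i$.

All four quadratic forms are diagonal in this basis. Indeed, the unitaries $\operatorname{diag}(u_0,\dots,u_{d-1})\otimes\operatorname{diag}(\bar u_0,\bar u_1)$ fix $\psi$, and they act on the basis vectors by the distinct characters $1$ and $u_k\bar u_i$. An inequality between these forms can thus be checked one basis vector at a time.

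**Lemma 5.** *For $\psi\ne0$, we have $D\le a+b$.*

*Proof.* Let $J=\mathbb E[\xi\xi'/(p\xi+q\xi')]$, where $\xi,\xi'$ are independent standard exponentials. In $\mathbb C^2$ we have $D(v\mid w)=|\det(v,w)|^2/\|w\|^2$. Substituting $P_g\psi=(\sqrt p\,\bar g_0,\sqrt q\,\bar g_1)$, and the corresponding expression for $Q_h\psi$, gives the following values.

| $\varphi$ | $a$ | $b$ |
|---|---|---|
| $\lvert1,0\rangle$ | $1-pJ$ | $1-qJ$ |
| $\lvert0,1\rangle$ | $1-qJ$ | $1-pJ$ |
| $\psi'$ | $J$ | $J$ |
| $\lvert k,i\rangle$, $k\ge2$ | $\ge0$ | $1$ |

As a function of $q$, the quantity $J$ is convex and symmetric about $1/2$. It equals $1$ at $q=0$ and $2/3$ at $q=1/2$. Hence
$$\tfrac23\le J\le1-\tfrac23q .\tag{3}$$
It follows that $a+b\ge1$ in every row. ∎

To compute $K$, let $w$ be a unit vector orthogonal to $G\psi$, which is nonzero almost surely. Put
$$X_{ik}=(\langle w|\otimes\langle i|)\,U|k\rangle,\qquad m_{ik}=\mathbb E|X_{ik}|^2 .$$

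**Lemma 6 (Proved in Appendix A).** *With $\kappa=q/p\in[0,1]$,*
$$m_{11}=\frac14-\frac\kappa8+\frac{\kappa^2}{40},\qquad m_{00}=\kappa m_{11},$$
$$m_{01}=\frac13-\frac\kappa{24}+\frac{\kappa^2}{120},\qquad m_{10}=\frac14+\frac\kappa{12}-\frac{\kappa^2}{24}+\frac{\kappa^3}{120}.$$

**Proposition 7 (Gate inequality).** *For $d=4$ and $\psi\neq0$, we have $K\le\frac12a+\frac23b$.*

*Proof.* We have $K(\varphi\mid\psi)=\mathbb E|\langle w,G\varphi\rangle|^2$, so the value of $K$ at $|k,i\rangle$ is $2m_{ik}$. We check the four rows of the table, using (3).

At $|1,0\rangle$, we have $K=2m_{01}\le2/3$, whereas
$$\tfrac12a+\tfrac23b=\tfrac76-J\left(\tfrac12+\tfrac q6\right)\ge\tfrac23+\tfrac q6+\tfrac{q^2}9 .$$

At $|0,1\rangle$, the bound $\kappa\le2q$ gives $K=2m_{10}\le\frac12+\frac\kappa6\le\frac12+\frac q3$, whereas
$$\tfrac12a+\tfrac23b=\tfrac76-J\left(\tfrac23-\tfrac q6\right)\ge\tfrac12+\tfrac{11q}{18}-\tfrac{q^2}9\ge\tfrac12+\tfrac q3 .$$

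At $\psi'$, we use $\sqrt pX_{00}+\sqrt qX_{11}=0$, which holds by the choice of $w$. It gives
$$K=2(m_{00}+m_{11})=\tfrac12+\tfrac\kappa4-\tfrac{\kappa^2}5+\tfrac{\kappa^3}{20}\le\tfrac34<\tfrac79\le\tfrac76J .$$

At $|k,i\rangle$ with $k\ge2$, unitarity gives $\sum_km_{ik}=1$ and symmetry gives $m_{i2}=m_{i3}$. Thus $K=1-m_{i0}-m_{i1}$. Since $m_{11}\ge3/20$ and $m_{10}\ge1/4$, both $m_{00}+m_{01}$ and $m_{10}+m_{11}$ are at least $1/3$. Hence $K\le2/3$. ∎

**Corollary 8.** *For all positive semidefinite matrices $\rho$ of the appropriate size,*
$$\mathbb E\,\Phi(L\rho L^\dagger)=\tfrac12\Phi(\rho),\tag{4}$$
$$\Phi(\rho)\le\mathbb E\,\Phi(P_g\rho P_g^\dagger)+\mathbb E\,\Phi(Q_h\rho Q_h^\dagger),\tag{5}$$
$$\mathbb E\,\Phi(G\rho G^\dagger)\le\tfrac12\mathbb E\,\Phi(P_g\rho P_g^\dagger)+\tfrac23\mathbb E\,\Phi(Q_h\rho Q_h^\dagger).\tag{6}$$

*Proof.* Suppose that $\varphi,\psi\in\mathbb C^2$ are orthonormal. Conditionally on $L\psi$, the law of $L\varphi$ is unitarily invariant. Hence $\mathbb E\,D(L\varphi\mid L\psi)=\frac12\mathbb E\|L\varphi\|^2=\frac12$. By homogeneity, $\mathbb E\,D(L\varphi\mid L\psi)=\frac12D(\varphi\mid\psi)$ whenever $\psi\ne0$.

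Now average this identity, Lemma 5 and Proposition 7 over Gaussian $\varphi,\psi$, and use (1). Here $\psi\ne0$ almost surely unless $\rho=0$. ∎

### 4.2 Induction over networks

Write $\theta=\sqrt{11/12}$.

**Theorem 9.** *Let $N$ be a network with $r(N)\ge r$, where $r\ge0$ is an integer. Then*
$$\mathbb E\,\Phi(\rho(N))\le c\;\mathbb E\operatorname{Tr}\rho(N),$$
*with $c=2\theta^{r+1}$ if $N$ has one root, and $c=4\theta^{r+1}$ if it has two. If $N$ has one root and that root is not on a gate, one can take $c=\theta^r$.*

*Proof.* For one root, we use induction on the number of gates and, subject to that, on the number of links. Note that $\theta^r\le2\theta^{r+1}$. Lemma 3 handles $r=0$, so assume $r\ge1$. The root is then not on the boundary.

**Case 1: a cap.** The matrix $\rho(N)$ has rank at most one, so $\Phi(\rho(N))=0$.

**Case 2: a link.** Removing the link leaves a network $N'$ with one root and $r(N')\ge r-1$. We have $\rho(N)=\frac12L\rho(N')L^\dagger$, where $L$ is independent of $N'$. By (4) and $\mathbb E L^\dagger L=I$, we can take $c=\frac12\cdot2\theta^r=\theta^r$.

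**Case 3: a gate.** Removing the gate leaves a network with three roots, none of them on a gate. Call its matrix $\rho'$, so that $\rho(N)=\frac12G\rho'G^\dagger$. Apply (6), and then apply (5) with $d=2$ to $Q_h\rho'Q_h^\dagger$. This gives
$$\mathbb E\,\Phi(G\rho'G^\dagger)\le\tfrac12\mathbb E\,\Phi(R_1\rho'R_1^\dagger)+\tfrac23\mathbb E\,\Phi(R_2\rho'R_2^\dagger)+\tfrac23\mathbb E\,\Phi(R_3\rho'R_3^\dagger).\tag{7}$$
Here $R_1=P_g$, $R_2=P_{g'}Q_h$ and $R_3=Q_{h'}Q_h$, with independent Gaussian vectors $g\in\mathbb C^4$ and $g',h,h'\in\mathbb C^2$. In particular, $\mathbb E R_j^\dagger R_j=I$.

Conditionally on $\|g\|$, the map $R_1$ closes two roots with a new link, up to a scalar factor. Conditionally on $g',h,h'$, each of $R_2,R_3$ closes two roots with caps. In all three cases we obtain a network with fewer gates and with a single root, which is not on a gate.

Each new network has $r(\cdot)\ge r-1$. To see this, take a path from its root to the boundary, prepend the removed gate, and replace the new link by that gate if it occurs. The result is a walk in $N$ with one more random node, counted with multiplicity.

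By induction, the right side of (7) is at most $\frac{11}6\theta^{r-1}\,\mathbb E\operatorname{Tr}\rho'$. Since $\frac{11}6\theta^{r-1}=2\theta^{r+1}$ and $\mathbb E G^\dagger G=I$, this completes the induction.

For two roots, apply (5) and regard $g$ and $h$ as caps. ∎

In the setting of Lemma 4 we have $\sum_y\operatorname{Tr}\rho_y=1$. Theorem 9 and Lemma 3 therefore give
$$\mathbb E\sum_y\gamma(\rho_y)\le4\,\theta^{\operatorname{dist}(A,F)} .\tag{8}$$

*Proof of Theorem 2.* If no third-layer gate acts on $v$, apply (8) with $A=\{v\}$. Otherwise, let $v'$ be the other qubit of that gate. The bound is trivial if $v'\in F$.

If $v'\notin F$, delete the gate and apply (8) with $A=\{v,v'\}$. The unnormalized states of $v$ in the original experiment have the form $T_i\rho_yT_i^\dagger$, where $T_0^\dagger T_0+T_1^\dagger T_1=I$. Keeping only the top eigenvector of $\rho_y$ shows that
$$\sum_i\lambda_{\max}(T_i\rho_yT_i^\dagger)\ge\lambda_{\max}(\rho_y).$$
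Thus $\sum_i\gamma(T_i\rho_yT_i^\dagger)\le\gamma(\rho_y)$. Finally, $\operatorname{dist}(A,F)\ge\operatorname{dist}(v,F)-1$ and $4/\theta<5$. ∎

## 5 Simulation with arbitrary connectivity

In this section networks have no boundary, and $\eta\in(0,1/2]$ is an accuracy parameter. All implicit constants are absolute.

### 5.1 Finite branching

We first replace the Gaussian averages by sums of constant length.

**Lemma 10.** *For each $d\in\{2,4\}$ there are finite families of nonzero vectors $g_\alpha\in\mathbb C^d$ and $h_\beta\in\mathbb C^2$, with $\sum g_\alpha g_\alpha^\dagger=I$ and $\sum h_\beta h_\beta^\dagger=I$, that have the following property. Inequality (5), and inequality (6) when $d=4$, remain true if the averages over $g,h$ are replaced by sums over these families and the right sides are multiplied by $1.01$. The same holds after any one unitary is applied to all the $g_\alpha$.*

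*Proof.* By Carathéodory's theorem, there is a finitely supported probability measure $\nu$ on the unit sphere of $\mathbb C^d$ that agrees with the uniform measure on polynomials in $(u,\bar u)$ of degree at most $2k+2$. Every unitary image of $\nu$ has the same property. For its atoms $u_\alpha$, set $g_\alpha=\sqrt{d\,\nu(u_\alpha)}\,u_\alpha$, and put $a'=\sum_\alpha D(P_{g_\alpha}\varphi\mid P_{g_\alpha}\psi)$.

Suppose that $\varphi,\psi$ are orthonormal. For unit $u$, both $x(u)=\|P_u\psi\|^2$ and $f(u)=D(P_u\varphi\mid P_u\psi)$ lie in $[0,1]$. Their product is a Gram determinant, which is a polynomial of degree four. Therefore $f\cdot(1-(1-x)^k)$ is a polynomial of degree at most $2k+2$, and it lies below $f$. For uniform $u$ we have $a=d\,\mathbb Ef(u)$, and so
$$a'\ge a-d\,\mathbb E(1-x(u))^k .$$
In a Schmidt basis of $\psi$ we have $x(u)\ge|u_0|^2/2$. The last term thus tends to zero as $k\to\infty$, uniformly in $\psi$.

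Fix $\zeta=10^{-3}$ and take $k$ large. By homogeneity, $a'\ge a-\zeta D$ for all $\varphi$ and all $\psi\ne0$. The same construction on $\mathbb C^2$ gives $b'\ge b-\zeta D$. Lemma 5 and Proposition 7 now yield
$$(1-2\zeta)D\le a'+b',\qquad K\le\tfrac12a'+\tfrac23b'+\tfrac76\zeta D\le1.01\left(\tfrac12a'+\tfrac23b'\right).$$
Averaging over Gaussian $\varphi,\psi$ finishes the proof. ∎

Repeating the derivation of (7) gives three families $\mathcal R_1,\mathcal R_2,\mathcal R_3$ of maps $\mathbb C^8\to\mathbb C^2$, each of constant size. With $c_1=1.01/2$ and $c_2=c_3=1.01^2\cdot2/3$, they satisfy
$$\mathbb E\,\Phi(G\rho G^\dagger)\le\sum_jc_j\sum_{R\in\mathcal R_j}\Phi(R\rho R^\dagger),\qquad\sum_{R\in\mathcal R_j}R^\dagger R=I,\qquad\sum_jc_j\le1.88.\tag{9}$$
Whenever we use these families, we rotate the vectors $g_\alpha\in\mathbb C^4$ by a fresh Haar unitary. Then, up to a fixed scalar, each member of $\mathcal R_1$ closes two legs with a link. The members of $\mathcal R_2$ and $\mathcal R_3$ close two legs with caps.

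### 5.2 Certificates

A *certificate* is a $2\times2$ matrix $H\succeq0$ such that
$$\operatorname{Tr}(H\sigma)\ge\Phi(\sigma)\qquad\text{for all }\sigma\succeq0 .$$
The identity is a certificate, and so is any average of certificates.

**Lemma 11.** *Given a $2\times2$ matrix $\sigma\succeq0$ with $\operatorname{Tr}\sigma\le4$, one can compute in constant time a certificate $S(\sigma)$ such that*
$$\|S(\sigma)\|\le5\eta^{-2},\qquad\operatorname{Tr}(S(\sigma)\sigma)\le\Phi(\sigma)+11\eta .$$

*Proof.* Put $\tilde\sigma=\sigma+\eta^2I$. For a uniform unit vector $u$, define
$$v_u=\frac{\tilde\sigma^{-1}u}{u^\dagger\tilde\sigma^{-1}u},\qquad S(\sigma)=\mathbb E\,v_uv_u^\dagger .$$
In an eigenbasis of $\sigma$, this matrix is diagonal and its entries are elementary integrals.

Since $u^\dagger v_u=1$, Cauchy–Schwarz gives $v_u^\dagger\tau v_u\ge1/(u^\dagger\tau^{-1}u)$ for every $\tau\succ0$, with equality when $\tau=\tilde\sigma$. By (2), and because $\Phi$ vanishes on singular $2\times2$ matrices, $S(\sigma)$ is a certificate. Moreover, $\operatorname{Tr}(S(\sigma)\tilde\sigma)=\Phi(\tilde\sigma)\le5$, which gives the norm bound.

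It remains to bound $\Phi(\tilde\sigma)-\Phi(\sigma)$. The partial derivatives in $x$ and $y$ of the integrand in (2) are at most $1/t$ and $1/(1-t)$. The interval $[\eta,1-\eta]$ therefore contributes at most $2\eta$ to the difference. Its complement contributes at most $2\eta(4+\eta^2)\le9\eta$. Singular $\sigma$ are covered by extending the integrand continuously by zero. ∎

The next lemma passes information through a random node.

**Lemma 12 (Transfer).** *Let $T$ be $L$ or $G$. Let $M\succeq0$ be a fixed matrix with $\|M\|\le10\eta^{-2}$ and*
$$\operatorname{Tr}(M\rho)\ge\mathbb E\,\Phi(T\rho T^\dagger)\qquad\text{for all }\rho\succeq0 .$$
*Given $M$ and a realization of $T$, a randomized algorithm running in time $O(\eta^{-6})$ outputs a certificate $H$ with $\|H\|\le5\eta^{-2}$ and*
$$\mathbb E\,[T^\dagger HT]\preceq M+O(\eta)I .$$
*The expectation is over $T$ and the randomness of the algorithm.*

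*Proof.* Set $k=\lceil\eta^{-6}\rceil$ and $\tau=\eta^5$, and draw independent copies $T_1,\dots,T_k$ of $T$. Starting from the maximally mixed state $\rho_1$, define
$$Y_s=T_s^\dagger S(T_s\rho_sT_s^\dagger)T_s-M,\qquad\rho_{s+1}=\Pi(\rho_s+\tau Y_s).$$
Here $\Pi$ is the Frobenius projection onto the density matrices, computed by projecting the eigenvalues onto the simplex. The output is the certificate
$$H=\frac1k\sum_{s=1}^kS(T\rho_sT^\dagger).$$
Both $T$ and $T_s$ are independent of $\rho_s$, so
$$\mathbb E[T^\dagger HT]-M=\frac1k\sum_s\mathbb EY_s .\tag{10}$$

Fix a density matrix $\rho$. Projection onto a convex set does not increase the distance to its points, so
$$\|\rho_{s+1}-\rho\|_F^2\le\|\rho_s-\rho\|_F^2-2\tau\operatorname{Tr}(Y_s(\rho-\rho_s))+\tau^2\|Y_s\|_F^2 .$$
Summing over $s$ and using $\|Y_s\|_F=O(\eta^{-2})$ gives
$$\frac1k\sum_s\operatorname{Tr}(Y_s(\rho-\rho_s))\le\frac1{\tau k}+O(\tau\eta^{-4})=O(\eta).$$
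Lemma 11 and the hypothesis on $M$ give $\mathbb E[\operatorname{Tr}(Y_s\rho_s)\mid\rho_s]\le11\eta$. Hence the trace of (10) against any density matrix is at most $O(\eta)$, as required. ∎

### 5.3 Computing conditional states

**Proposition 13.** *There is a randomized algorithm that takes a realization of a network with two roots and $O(n)$ nodes, runs in time $n\,\eta^{-O(1)}$, and outputs a unit vector $\hat\psi\in\mathbb C^4$ with*
$$\mathbb E\,D(Z\mid\hat\psi)\le O(\eta)\,\mathbb E\|Z\|^2 .$$

*Proof.* **Step 1: the recursion.** For a network $N$ with one root, define a certificate $H(N,r)$ as follows. If $r=0$, return $I$. Otherwise, inspect the node that carries the root.

- If it is a cap $v$, return $S(vv^\dagger/\|v\|^2)$.
- If it is a link, remove it to obtain $N'$. Apply Lemma 12 to the removed link, with $M=\frac12H(N',r-1)$.
- If it is a gate, remove it. For each map $R$ in (9), let $N_R$ be the network obtained by closing two legs as $R$ prescribes. Apply Lemma 12 to the removed gate, with
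$$M=\sum_jc_j\sum_{R\in\mathcal R_j}R^\dagger H(N_R,r-1)R .$$

By (4), (9) and the definition of a certificate, $M$ satisfies the hypotheses of Lemma 12 in every realization.

**Step 2: the error.** Let $e_r$ be the least constant such that
$$\mathbb E[Z^\dagger H(N,r)Z]\le e_r\,\mathbb E\|Z\|^2$$
for all networks with one root. Define $e'_r$ in the same way for networks whose root is not on a gate. At a cap, $Z$ is parallel to $v$, so for $r\ge1$ the ratio is at most $11\eta$.

At a random node, write $Z=TZ'/\sqrt2$. The recursive calls never see the removed node, so $T$ is independent of $(Z',M)$. Lemma 12 gives
$$2\,\mathbb E[Z^\dagger HZ]\le\mathbb E[Z'^\dagger MZ']+O(\eta)\,\mathbb E\|Z'\|^2,\qquad2\,\mathbb E\|Z\|^2=\mathbb E\|Z'\|^2 .$$
At a link, $\mathbb E[Z'^\dagger MZ']\le\frac12e_{r-1}\mathbb E\|Z'\|^2$.

At a gate, $RZ'$ is a fixed multiple of the value of $N_R$, and the root of $N_R$ is not on a gate. By linearity of expectation,
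$$\mathbb E[Z'^\dagger MZ']\le e'_{r-1}\sum_jc_j\sum_{R\in\mathcal R_j}\mathbb E\|RZ'\|^2\le1.88\,e'_{r-1}\,\mathbb E\|Z'\|^2 .$$
No independence between different branches is needed.

Thus, for an absolute constant $C_0$,
$$e'_r\le\tfrac12e_{r-1}+C_0\eta,\qquad e_r\le\max\{e'_r,\ 1.88\,e'_{r-1}+C_0\eta\}.$$
Put $\mu=\sqrt{0.94}$. Starting from $e_0=e_0'=1$, induction gives
$$e'_r\le\mu^r+25C_0\eta,\qquad e_r\le2\mu^{r+1}+48C_0\eta .$$
Hence $e_r=O(\eta)$ for some $r=O(\log(1/\eta))$. The branching is bounded, so the recursion makes $\eta^{-O(1)}$ calls.

**Step 3: two roots.** Let $R$ range over the maps $P_{g_\alpha}$ and $Q_{h_\beta}$ of Lemma 10 with $d=2$. Each of them closes one root with a cap. Put
$$M=1.01\sum_RR^\dagger H(N_R,r)R .$$
By Step 2, $\mathbb E[Z^\dagger MZ]\le O(\eta)\mathbb E\|Z\|^2$. By Lemma 10, $\operatorname{Tr}(M\rho)\ge\Phi(\rho)\ge\gamma(\rho)$ for all $\rho\succeq0$.

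Take $\rho$ to be the projection onto two lowest eigenvectors of $M$. Then $\gamma(\rho)=1$, so the second smallest eigenvalue of $M$ is at least $1/2$. A lowest unit eigenvector $\hat\psi$ therefore satisfies $D(Z\mid\hat\psi)\le2Z^\dagger MZ$. ∎

### 5.4 Sampling and output probabilities

**Theorem 14.** *There are randomized algorithms, running in time $\mathrm{poly}(n/\varepsilon)$, with the following guarantees on every depth-three architecture without idle qubits.*

1. *The first samples from a distribution $q_C$ with $\mathbb E_C\,d_{\rm TV}(q_C,p_C)\le\varepsilon$.*
2. *For any fixed $x$, the second outputs $\hat p$ with $\mathbb E|\hat p-p_C(x)|\le\varepsilon2^{-n}$.*

Replacing $\varepsilon$ by $\varepsilon\delta$ and applying Markov's inequality gives Theorem 1.

*Proof.* **Step 1: conditional states.** List the gates layer by layer as $U_1,\dots,U_m$, where $m\le3n/2$. Let $A_t$ be the pair on which $U_t$ acts. For a string $y$ on the other qubits, put
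$$Z_t(y)=(\langle y|\otimes I_{A_t})\,U_{t-1}\cdots U_1|0^n\rangle\in\mathbb C^4 .$$
No earlier third-layer gate acts on $A_t$. By Lemma 4, $Z_t(y)$ is therefore the value of a network with two roots.

Draw a random seed for each $t$, and let $\hat\psi_t(y)$ be the output of Proposition 13 with that seed. Each algorithm below evaluates it at only one $y$ for each $t$. Set
$$\Delta=\sum_t\sum_y\|Z_t(y)\|\sqrt{D(Z_t(y)\mid\hat\psi_t(y))}.$$
Since $\sum_y\|Z_t(y)\|^2=1$, Cauchy–Schwarz gives $\mathbb E\Delta=O(n\sqrt\eta)$. Choose $\eta=\Theta(\varepsilon^2/n^2)$ so that $4\,\mathbb E\Delta\le\varepsilon$.

**Step 2: sampling.** Consider the following chain from [BGL22]. Start at $x^0=0^n$. At step $t$, keep the restriction $y$ of $x^{t-1}$ to the complement of $A_t$, and redraw the two bits on $A_t$ from the Born distribution of $U_tZ_t(y)$.

By induction, $x^t$ has the output distribution of the first $t$ gates, and the string $y$ occurs at step $t$ with probability $\|Z_t(y)\|^2$. Let $\mathsf P$ be the law of the path $(x^0,\dots,x^m)$.

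The sampler runs this chain with $\hat\psi_t(y)$ in place of $Z_t(y)$, and outputs $x^m$. Call its path law $\mathsf Q$. The trace distance between the states $Z/\|Z\|$ and $\hat\psi$ is $\sqrt{D(Z\mid\hat\psi)}/\|Z\|$. Coupling the two chains until their first disagreement gives $d_{\rm TV}(\mathsf P,\mathsf Q)\le\Delta$. Averaging over the seeds and the circuit proves the first claim.

**Step 3: probabilities.** The time reversal of $\mathsf P$ starts from $p_C$. At step $t$, it redraws the bits on $A_t$ from the Born distribution of $Z_t(y)$. Let $\mathsf R(\cdot\mid x)$ be the law of the backward path from $x^m=x$ that uses $\hat\psi_t(y)$ instead. The same coupling gives $d_{\rm TV}(\mathsf P,p_C\mathsf R)\le\Delta$.

Draw a path $\pi$ from $\mathsf R(\cdot\mid x)$, and set
$$\tilde p(x)=\mathsf Q(\pi)/\mathsf R(\pi\mid x).$$
Both path probabilities are explicit products, with $\mathsf Q(\pi)=0$ unless $x^0=0^n$. For fixed circuit and seeds,
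$$\sum_x\mathbb E_\pi|\tilde p(x)-p_C(x)|\le\|\mathsf Q-p_C\mathsf R\|_1\le4\Delta .$$
This proves the second claim when $x$ is uniform.

For fixed $x$, choose a uniform string $s$, and absorb the bit flips it specifies into the last gate on each qubit. The resulting circuit $C^s$ has the law of $C$ and is independent of the uniform string $x\oplus s$. Since $p_{C^s}(x\oplus s)=p_C(x)$, we can apply the estimator to $(C^s,x\oplus s)$. ∎

## 6 Space-evolving block decimation

**Setup.** Suppose that the qubits form a rectangular grid and that the gates act on nearest neighbors. SEBD [NLD+22] measures the columns from left to right. Before measuring a column, it applies the remaining gates in that column's backward light cone. After the measurement, all unmeasured qubits beyond the next three columns are still in the state $|0\rangle$. The state of those three columns is stored as a matrix product state, with one site per row.

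Fix $\ell\ge6$ and $\chi=2^{6\ell}$. We compress the state to bond dimension $\chi$, and renormalize it, after each block of $2\ell$ columns.

Let $\tau_j(\Psi)$ be the squared distance from $\Psi$ to the vectors of Schmidt rank at most $\chi$ across the cut between rows $j$ and $j+1$. A sweep of truncated singular value decompositions produces a vector $\Psi'$ of bond dimension at most $\chi$ with
$$\|\Psi-\Psi'\|^2\le\sum_j\tau_j(\Psi)\tag{11}$$
by [Ose11, Theorem 2.2].

**Lemma 15.** *Condition on everything that happens before a block, and let $\Psi$ be the normalized state just before the compression that ends it. Then $\mathbb E\,\tau_j(\Psi)\le36n^2\theta^{\ell-5}$ for every $j$.*

*Proof.* Number the columns of the block $1,\dots,2\ell$. The gates applied during the block form a depth-three circuit that is independent of the past. Its input is a fixed state on columns $1,2,3$ and $|0\rangle$ elsewhere.

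**Step 1: reduction to product states.** Split the qubits of columns $2\ell+1,\dots,2\ell+3$ into two sets. Let $W$ consist of those in rows $j-\ell+1,\dots,j+\ell$, and let $F_0$ consist of the others. Measure $W$ as well as the block, and let $\Psi_x$ be the unnormalized vector on $F_0$ for the outcome $x$. Define
$$\mathcal E=\sum_x\operatorname{dist}(\Psi_x,\ \text{product vectors across the cut})^2 .$$
A sum of $2^{|W|}\le\chi$ product vectors has Schmidt rank at most $\chi$. Hence the Born average of $\tau_j(\Psi)$ is at most $\mathcal E$.

The quantity $\sqrt{\mathcal E}$ is the distance from the circuit's output vector to a fixed set. It is therefore 1-Lipschitz in that vector.

**Step 2: deleting one gate.** Consider a gate on a measured pair $A$, and suppose that no later gate touches $A$. Let $\mathcal E'$ be the value of $\mathcal E$ after this gate is deleted. In the smaller circuit, let $\rho_y$ be the unnormalized state of $A$ given the other outcomes $y$.

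Approximate each conditional vector on $A\cup F_0$ by its leading Schmidt term. The output of the smaller circuit is then within distance $(\sum_y\gamma(\rho_y))^{1/2}$ of a vector
$$\sum_y|y\rangle\otimes\alpha_y\otimes\beta_y,$$
with $\alpha_y$ on $A$ and $\beta_y$ on $F_0$. For a vector of this form, applying a unitary on $A$ does not change $\mathcal E$. Using the Lipschitz property twice gives
$$\sqrt{\mathcal E}\le\sqrt{\mathcal E'}+2\Big(\sum_y\gamma(\rho_y)\Big)^{1/2}.\tag{12}$$

**Step 3: cutting the circuit.** Mark the gates joining columns $\ell$ and $\ell+1$, and the gates joining rows $j$ and $j+1$ in columns beyond $\ell$. Also mark every gate in their forward light cones. Delete the marked gates one at a time, in decreasing order of layer.

The remaining circuit acts separately on the left, upper right and lower right parts of the block. Its input is a product across these parts, and the left part is entirely measured. It therefore has $\mathcal E=0$.

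Let $F$ be the union of $F_0$ and columns $1,2,3$. A forward light cone extends at most two steps beyond its first gate, so every marked gate is at distance at least $\ell-5$ from $F$. Thus (8) applies at each deletion, and gives $\mathbb E\sum_y\gamma(\rho_y)\le4\theta^{\ell-5}$. There are at most $3n/2$ deletions. By (12) and Cauchy–Schwarz,
$$\mathbb E\,\mathcal E\le4(3n/2)^2\cdot4\theta^{\ell-5}=36n^2\theta^{\ell-5}.\qquad∎$$

**Theorem 16.** *On every nearest-neighbor depth-three grid architecture without idle qubits, SEBD with a suitable $\ell=O(\log(n/\varepsilon))$ runs in time $\mathrm{poly}(n/\varepsilon)$ and achieves both guarantees of Theorem 14.*

*Proof.* Only $O(\ell)$ gates cross a given cut during a block. All bond dimensions are therefore $2^{O(\ell)}$, which gives the running time.

Consider the process that performs only the first $h$ compressions. The processes with indices $h-1$ and $h$ agree until the $h$-th compression. After that, they apply the same exact measurement to $\Psi$ and to $\Psi'/\|\Psi'\|$, whose trace distance is at most $\|\Psi-\Psi'\|$. Summing over $h$ and using (11) and Lemma 15 gives
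$$\mathbb E\,d_{\rm TV}(q_C,p_C)\le6n^{5/2}\theta^{(\ell-5)/2}.$$
We choose $\ell$ so that this is at most $\varepsilon/2$.

By prescribing the measurement outcomes, SEBD computes its own output probability $q_C(x)$ exactly. The random bit flips in the proof of Theorem 14 then give the second guarantee. ∎

## Appendix A. Moments of a Haar unitary along an orthogonal direction

We use the standard fact that, for $N\ge2k$, the $k\times k$ corner of a Haar element of $U(N)$ has density proportional to $\det(I-X^\dagger X)^{N-2k}$ on $\{\|X\|\le1\}$ [For10, Section 3.8]. For $N=4$ and $k=2$, the corner is uniform on this ball.

*Proof of Lemma 6.* **Step 1: a Kac–Rice formula.** For a unit vector $v\in\mathbb C^2$, let $X(v)$ be the matrix with entries $(\langle v|\otimes\langle i|)U|k\rangle$, where $i,k\in\{0,1\}$. Put $y=G\psi/\sqrt2$.

If $v$ is uniform and $y$ is fixed, the event $|\langle v,y\rangle|\le\epsilon$ has probability $\min(1,\epsilon^2/\|y\|^2)$. Let $f$ be a continuous function of the moduli of the entries. Dominated convergence gives
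$$\mathbb Ef(X(w))=\lim_{\epsilon\to0}\epsilon^{-2}\,\mathbb E\left[\|y\|^2\,\mathbf 1\{|\langle v,y\rangle|\le\epsilon\}\,f(X(v))\right].$$
By invariance of $U$, we may set $v=|0\rangle$ on the right. Then $X$ is the corner of $U$, and $y_0=\sqrt pX_{00}+\sqrt qX_{11}$. The term $|y_0|^2$ in $\|y\|^2$ contributes nothing to the limit.

Given the first two rows of $U$, the last two form a uniform orthonormal basis of the orthogonal complement. The conditional mean of $|y_1|^2$ is therefore $p\,\omega/2$, where
$$\omega=(1-|X_{00}|^2-|X_{10}|^2)+\kappa(1-|X_{01}|^2-|X_{11}|^2).$$
The unit ball is convex and contains a neighborhood of zero, so the integrals over its slices are continuous at $y_0=0$. It follows that the required moments are those of
$$X=\begin{pmatrix}\sqrt q\,z&X_{01}\\X_{10}&-\sqrt p\,z\end{pmatrix},$$
where $(z,X_{01},X_{10})\in\mathbb C^3$ has density proportional to $\omega\,\mathbf 1\{\|X\|\le1\}$.

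**Step 2: integrating out $X_{10}$.** Put $B=|X_{01}|^2$, and define $t$ by $|X_{11}|^2=(1-B)t$. Then $|X_{00}|^2=(1-B)\kappa t$, so $m_{00}=\kappa m_{11}$. Completing the square gives
$$\det(I-X^\dagger X)=(1-B)\left[(1-t)(1-\kappa t)-|X_{10}-c|^2\right],\qquad c=-\frac{X_{00}X_{11}\overline{X_{01}}}{1-B}.$$
Up to a null set, $\|X\|\le1$ therefore means that $B,t\in(0,1)$ and that $X_{10}$ lies in the disc with center $c$ and squared radius $(1-t)(1-\kappa t)$. The mean of $|X_{10}|^2$ over this disc is $B\kappa t^2+\frac12(1-t)(1-\kappa t)$.

Changing variables from $|z|^2$ to $t$ contributes a factor proportional to $1-B$. So the density of $(B,t)$ is proportional to
$$(1-B)(1-t)(1-\kappa t)\,(\omega_0-B\omega_1),\tag{13}$$
where
$$\omega_0=\tfrac12(1-\kappa t)(1+t)+\kappa(1-t),\qquad\omega_1=\kappa(1-t)^2 .$$
Write $[f]=\int_0^1(1-t)(1-\kappa t)f(t)\,dt$. Integrating these polynomials gives
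$$[\omega_0]=\frac13+\frac\kappa{12}-\frac{\kappa^2}{60},\qquad[\omega_1]=\frac\kappa4-\frac{\kappa^2}{20},$$
$$[t\omega_0]=\frac18-\frac\kappa{20}+\frac{\kappa^2}{120},\qquad[t\omega_1]=\frac\kappa{20}-\frac{\kappa^2}{60}.$$
The total mass of (13) is $[\omega_0]/2-[\omega_1]/6=1/6$. Hence
$$m_{01}=\mathbb EB=[\omega_0]-\tfrac12[\omega_1],\qquad m_{11}=\mathbb E(1-B)t=2[t\omega_0]-\tfrac12[t\omega_1],$$
and these are the stated values.

**Step 3: integrating out $X_{01}$.** Now take $B=|X_{10}|^2$ instead. The same calculation gives (13) with
$$\omega_0=(1-\kappa t)+\tfrac\kappa2(1-t)(1+\kappa t),\qquad\omega_1=(1-\kappa t)^2 .$$
In this case
$$[\omega_0]=\frac12-\frac\kappa6+\frac{\kappa^2}{12}-\frac{\kappa^3}{60},\qquad[\omega_1]=\frac12-\frac\kappa2+\frac{\kappa^2}4-\frac{\kappa^3}{20}.$$
The total mass is again $1/6$, and $m_{10}=[\omega_0]-\frac12[\omega_1]$ has the stated value. ∎
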